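\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newcommand{\oh}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\sA}{\mathsf A}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\pagestyle{headings}
\title{Relative Canonical Rings of a Family of Varieties}
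\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relative canonical ring of a fibration over a curve, with generic fiber of general type, is generated in degree bounded by the dimension and the volume of that fiber, whatever the singular fibers are. The fibers of the relative canonical models form a bounded family. The same holds in mixed characteristic, outside a finite set of primes depending only on the dimension and the volume, and over a base of any dimension after blowing up the base. With a projective degree in place of the volume, the bound holds for every Kodaira dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to S$ be a relatively minimal fibration of curves of genus $g\ge2$ over a curve, and let $\cR(f)=\bigoplus_{n\ge0}f_*(\omega_{X/S}^{\otimes n})$. By a theorem of Artin and Winters (\cite{aw}), the fibers have finitely many numerical types for each $g$, apart from the lengths of their $(-2)$-chains. Konno (\cite{konno}), answering the 1-2-3 problem of Reid (\cite{reid2}), proved over $\CC$ that $\cR(f)$ is generated in degree $\le4$. Lee (\cite{lee}) worked over an arbitrary discrete valuation ring, showed that $\omega_{X/S}^{\otimes n}$ is globally generated for $n\ge2$ and that $\cR(f)$ is generated in degree $\le5$, and asked what happens over a base of higher dimension.

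In this paper we prove such finiteness statements for fibers and bases of arbitrary dimension. The simplest case is the following.

\medskip
\emph{Given $d$ and $v$, there is an integer $N$ with this property. Let $S$ be an excellent Dedekind scheme whose function field has characteristic zero and whose residue characteristics are zero or greater than $N$. Let $f\colon X\to S$ be flat and projective, with $X$ regular, and suppose that the generic fiber is a geometrically integral $d$-fold of general type and volume $\le v$. Then $\cR(f)$ is generated in degree $\le N$, and the fibers of the canonical model $\Proj\cR(f)\to S$ belong to finitely many algebraic families depending only on $d$ and $v$.}
\medskip

Theorem \ref{main} covers every Kodaira dimension. It also covers a base of any dimension after a blow-up, with $N$ independent of $\dim S$. Examples in Section \ref{remarks} show that the blow-up is necessary, and that for $d\ge2$ the bound must depend on $v$.

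Over $\CC$, finite generation without a bound is due to Birkar, Cascini, Hacon and McKernan (\cite{bchm}). If $f$ is semistable, the fibers of $\Proj\cR(f)$ are stable varieties, which are bounded by \cite{alexeev}, \cite{karu} and \cite{hmx}. These results do not apply to a general $f$, whose canonical model has nonreduced fibers and is changed by semistable reduction. Birkar (\cite{birkar}) and Birkar and Qu (\cite{bq}) construct relatively bounded toroidal models of fibrations over curves. Such models need not have canonical singularities, and their resolutions are unbounded, as $xy=t^k$ already shows. In mixed characteristic, the minimal model program for $d=2$ and $p>5$ is established in \cite{bmp}; see \cite{chung} for stable reduction when $p$ is large compared with $v$. As far as I know, the bound above is new even for complex threefolds fibered over a curve. In mixed characteristic and for $d\ge3$, finite generation itself appears to be new in this generality.

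We follow Karu's plan (\cite{karu}) of taking the canonical ring of a universal toroidal family and restricting it by an extension theorem. Spreading a toroidalization out to large primes is an idea of Denef (\cite{denef}). The difficulty is that relative canonical rings do not commute with base change, and $S$ meets the boundary of the parameter space to an unbounded order. Our main step, Proposition \ref{local}, replaces the parameter space by a larger one, still of finite type, over which the local canonical rings do commute with all the base changes that we need. We then express global base change as the vanishing of certain Tor groups. This is a constructible condition, so it passes from characteristic zero to large characteristic.

\section{Statement of the Problem}

\subsection{Settings}\label{settings}
Fix positive integers $d$ and $\delta$. We consider the following data.
\begin{enumerate}
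\item $S$ is a regular integral Noetherian scheme whose function field $K$ has characteristic zero.
\item $V$ is a geometrically integral variety of dimension $d$ over $K$.
\item $V$ is birational over $K$ to a closed subvariety of degree $\le\delta$ in a projective space.
\end{enumerate}
A \emph{model} of $V$ is a projective morphism $f\colon X\to S$ from a normal integral scheme, with a birational identification of its generic fiber with $V$. If $X$ is regular, then $f$ is a local complete intersection morphism and $\omega_{X/S}$ is invertible. We put
$$\cR(V/S)=\bigoplus_{n\ge0}f_*(\omega_{X/S}^{\otimes n}).$$
This does not depend on the regular model, since a birational map between two of them is defined in codimension one and pulls back pluricanonical forms. We write snc for strict normal crossings.

\subsection{Object}
Our goal is the following theorem.

\begin{tm}\label{main}
There are an integer $N$, finitely many affine schemes $T_i$ of finite type over $\ZZ$, and finitely generated graded $\oh_{T_i}$-algebras $\cU_i$, all depending only on $d$ and $\delta$, with the following property.

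Let $S$ and $V$ be as in \ref{settings}, with all residue characteristics of $S$ zero or greater than $N$. Then there is a nonzero ideal sheaf $\cI\subset\oh_S$ such that, for every birational morphism $S'\to S$ from a regular integral Noetherian scheme on which $\cI$ becomes the ideal of a divisor with snc support,
\begin{enumerate}
\item $V$ has a regular model over $S'$;
\item over every local ring of $S'$, the algebra $\cR(V/S')$ is a pull-back of some $\cU_i$;
\item $\cR(V/S')$ has its generators and relations in degree $\le N$.
\end{enumerate}
\end{tm}

If $\dim S=1$ we can take $S'=S$. If $S$ is a smooth complex variety, we can take any log resolution of $\cI$. The consequences for base point freeness and for canonical models are Corollaries \ref{free} and \ref{can}.

\subsection{Observation}\label{obs}
Since $K$ is infinite, a general linear projection lets us assume that $V$ is a hypersurface of degree $\le\delta$ in $\PP^{d+1}_K$.

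Suppose that $V$ is of general type with volume $\le v$. By \cite{hm}, \cite{tak1} and \cite{tsuji}, there is an integer $r_d$, depending only on $d$, such that the $r_d$-canonical map is birational. This map is defined over $K$, and its image has degree $\le r_d^dv$. So condition (3) of \ref{settings} is automatic, and $N$ depends only on $d$ and $v$.

\section{Lemmas}

Let $\sigma$ be the monoid of lattice points of a rational polyhedral cone, and let $\pi\colon\sigma\to\NN^r$ be a homomorphism. Let $e_1,\dots,e_r$ be the basis of $\NN^r$. We say that $\pi$ has \emph{type $(M,q)$} if the cone is spanned by at most $q$ elements $w_i\in\sigma$ with $\pi(w_i)=Me_{j(i)}$, and every $j$ occurs as some $j(i)$. For an integral linear form $m$ on $\sigma$, put
$$\mu_m(u)=\min\{m(w): w\in\sigma,\ \pi(w)=u\}\in\ZZ\cup\{+\infty\}.$$
Let $\lambda_m$ be the linear form on $\QQ^r$ with $\lambda_m(Me_j)=\min\{m(w_i):j(i)=j\}$. The first lemma is a simple case of Gomory's periodicity in integer programming (\cite{gomory}).

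\begin{lm}\label{lattice}
Let $\pi$ have type $(M,q)$.
\begin{enumerate}
\item We have $\mu_m\ge\lambda_m$ on $\NN^r$, with equality on $M\NN^r$.
\item If $u_j\ge qM$, then $\mu_m(u+Me_j)=\mu_m(u)+\lambda_m(Me_j)$.
\end{enumerate}
\end{lm}

\begin{proof}
Write $w\in\sigma$ as $\sum a_iw_i$ with real $a_i\ge0$. Then $\sum_{j(i)=j}a_i=\pi(w)_j/M$, which gives $m(w)\ge\lambda_m(\pi(w))$. Adding vectors $w_i$ that attain the minima $\lambda_m(Me_j)$ gives the equality in (1) and the inequality $\le$ in (2). If $\pi(w)=u+Me_j$ and $u_j\ge qM$, then $a_i\ge1$ for some $i$ with $j(i)=j$. Hence $w-w_i\in\sigma$, and $m(w)\ge\mu_m(u)+\lambda_m(Me_j)$.
\end{proof}

We will use a standard fact on monomials. Let $t_1,\dots,t_s$ be a regular sequence in a Noetherian local ring $O$, and let $I\subset\ZZ[t_1,\dots,t_s]$ be a monomial ideal. The Taylor resolution of $I$ stays exact over $O$ (\cite[Exercise 17.11]{eisenbud}), so
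\begin{equation}\label{taylor}
I\Lt_{\ZZ[t]}O=IO.
\end{equation}
In particular, $I\mapsto IO$ preserves finite intersections.

\begin{lm}\label{tor}
Let $O$ be a regular local ring and $F$ a bounded complex of $O$-modules. Suppose that $H_i(F\Lt k(\mathfrak p))=0$ for every prime $\mathfrak p$ and all $i\ge\max(1,\hgt\mathfrak p)$. Then $H_i(F)=0$ for $i>0$, and $H_0(F)$ is torsion free.
\end{lm}

\begin{proof}
Let $i\ge0$ be the largest index with $H_i(F)\ne0$; if there is none, we are done. Let $\mathfrak p$ be an associated prime of $H_i(F)$, of height $e$. Using the Koszul resolution of $k(\mathfrak p)$, we see that $H_{i+e}(F\Lt k(\mathfrak p))$ is the socle of $H_i(F)_{\mathfrak p}$, which is nonzero. Therefore $i+e<\max(1,e)$, so $i=e=0$.
\end{proof}

\begin{lm}\label{constr}
Let $A$ be a regular ring of finite type over $\ZZ$, let $\cU\subset\cE$ be finitely generated $A$-algebras, and put $Q=\cE/\cU$. For each $i$, the set of $b\in\Spec A$ with $\Tor^A_i(Q,k(b))\ne0$ is constructible.
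\end{lm}

\begin{proof}
Let $A'$ be a quotient domain of $A$. By the long exact sequence, $\Tor_i^A(Q,A')$ is an extension of two modules. One is a finite $\cU\otimes A'$-module. The other is the quotient of a finite $\cE\otimes A'$-module by a finite $\cU\otimes A'$-submodule. The generic freeness lemma of Hochster and Roberts (\cite[Lemma 8.1]{hr}) says that modules of either kind become free after inverting one nonzero element of $A'$. Only finitely many $i$ matter, since $A$ is regular of finite dimension. So on a dense open subset of $\Spec A'$ all these Tor modules are free, and there $\Tor_i^A(Q,k(b))=\Tor_i^A(Q,A')\otimes k(b)$. Noetherian induction finishes the proof.
\end{proof}

The last two lemmas are relative forms of known theorems in characteristic zero.

\begin{lm}\label{fg}
If $f\colon X\to T$ is a projective morphism of smooth quasi-projective varieties in characteristic zero, then $\bigoplus_nf_*(\omega_{X/T}^{\otimes n})$ is finitely generated.
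\end{lm}

\begin{proof}
We may assume that $X$ and $T$ are projective over $\CC$. Let $H$ be $\dim T+1$ times a very ample divisor on $T$. By \cite[Theorem 1.4]{ps}, every $f_*\oh_X(n(K_X+f^*H))$ is globally generated. The divisor $f^*H$ is $\QQ$-linearly equivalent to a klt boundary, so the section ring of $K_X+f^*H$ is finitely generated by \cite[Corollary 1.1.2]{bchm}. Finally, $H$ and $K_T$ are locally trivial on $T$.
\end{proof}

We need two more theorems. Kawamata (\cite{kawamata}) proved that if a Cartier divisor on a complex algebraic scheme has canonical singularities, then so does the ambient scheme near it. Takayama (\cite{tak2}; see also \cite[Theorem 1.6]{gp}) proved the following. Let $X$ be a smooth complex variety, projective over a smooth curve, and let $X_0$ be a smooth component of a fiber. Then every section of $nK_{X_0}$ extends to a section of $n(K_X+X_0)$ near that fiber.

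\begin{lm}\label{ext}
Let $g\colon Y\to T$ be a projective morphism to a complex affine variety, and let $b\in g(Y)$ be a closed point. Let $\theta$ be a function on $T$ which vanishes at $b$ and is a nonzerodivisor on $Y$ along $g^{-1}(b)$. Suppose that the scheme $Y_0=\{\theta=0\}\subset Y$ is a variety with canonical singularities. Then, after shrinking $T$ around $b$, so is $Y$, and for $n\ge1$ the sequence
$$0\longrightarrow g_*\oh(nK_Y)\stackrel{\theta}{\longrightarrow}g_*\oh(nK_Y)\longrightarrow g_*\oh(nK_{Y_0})\longrightarrow0$$
is exact at $b$.
\end{lm}

\begin{proof}
The first assertion follows from Kawamata's theorem and the properness of $g$. For the second, only surjectivity is in question. Choose a projective closure $\bar T$ on which $\theta$ defines a morphism to $\PP^1$. Choose a smooth projective $X\to\bar T$ which is a resolution of $Y$ over $T$, and on which the strict transform $X_0$ of $Y_0$ is smooth.

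A section $\tau$ of $nK_{Y_0}$ is a rational section of $nK_{X_0}$ whose poles lie over $\bar T\setminus T$. If $X_0$ maps to the point $b$, there are no poles, and Takayama's theorem extends $\tau$. Otherwise, take a very ample $H$ on $\bar T$ and a section $a$ of $H$, with $a(b)\ne0$, such that $a^n\tau$ is a regular section of $n(K_{X_0}+H)$. Let $p\colon X'\to X$ be the double cover branched along the pull-back of a general member of $|2H|$. Both $X'$ and $p^{-1}(X_0)$ are smooth and connected, and $K_{X'}=p^*(K_X+H)$. Apply Takayama's theorem to $X'\to\PP^1$ and $p^*(a^n\tau)$, average over the covering involution, and divide by $a^n$.

In both cases $\tau$ extends to a section of $n(K_X+X_0)$ over a neighborhood of $b$. This gives a section of $n(K_Y+Y_0)$, and $Y_0$ is principal.
\end{proof}

\section{Universal Families and Local Canonical Rings}

All log schemes below are fine and saturated (\cite{kato1}), and $\overline{\mathcal M}$ denotes the characteristic monoid.

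\begin{pr}\label{families}
There are a ring $\Lambda=\ZZ[1/N_0]$, positive integers $M$ and $q$, and finitely many projective log smooth morphisms $\cX\to B$ over $\Lambda$, such that:
\begin{enumerate}
\item $B$ is integral, smooth and projective over $\Lambda$, with the log structure of a relative snc divisor $\Delta$;
\item over $B^\circ=B\setminus\Delta$, the log structure of $\cX$ is trivial, and the fibers are smooth and geometrically integral of dimension $d$;
\item for each geometric point $\xi$ of $\cX$, with image $\beta$ in $B$, the map
$$\pi\colon\sigma_\xi=\Hom(\overline{\mathcal M}_{\cX,\xi},\NN)\to\Hom(\overline{\mathcal M}_{B,\beta},\NN)$$
has type $(M,q)$;
\item for each field $K$ over $\Lambda$, every geometrically integral hypersurface of degree $\le\delta$ in $\PP^{d+1}_K$ is birational to the fiber over a $K$-point of some $B^\circ$.
\end{enumerate}
\end{pr}

\begin{proof}
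The hypersurfaces in (4) are parametrized by a scheme $H$ of finite type over $\ZZ$. Let $H'$ be an integral locally closed subscheme of $H_\QQ$, and compactify the universal hypersurface over $H'$. By weak toroidalization over $\QQ$ (\cite[Theorem 1.1]{adk}), projective birational modifications of source and target turn it into a toroidal morphism $\cX\to B$ of smooth projective varieties with snc boundaries. Discard the components of the boundary of $\cX$ which do not lie over the boundary $\Delta$ of $B$. The pull-back of $\Omega^1_B(\log\Delta)$ is still a subbundle of the log cotangent bundle of $\cX$. So the morphism is still log smooth, and (2) holds.

Next we argue as in \cite[\S4]{ak}. The cone complex of $B$ is a subfan of an orthant. Choose a projective regular subdivision of this orthant in which the image of every cone of $\cX$ is a union of cones. Replace $B$ by the corresponding log blow-up, and $\cX$ by its logarithmic pull-back. Each new cone of $\cX$ is the intersection of an old cone with the preimage of a cone $\tau$ of the subdivision. Its image is a convex union of faces of $\tau$, hence a face. No nonzero vector maps to zero, because the boundary of $\cX$ lies over $\Delta$. So every ray maps onto a ray. Every ray at $\beta$ is hit by a ray of $\sigma_\xi$, since an equation of a component of $\Delta$ through $\beta$ vanishes at $\xi$. There are finitely many cones, so (3) holds for some $M$ and $q$.

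Over a dense open subset of $H'$, the map from $B$ is an isomorphism, and the fibers of $\cX$ are birational to the given hypersurfaces. By Noetherian induction, finitely many such families account for all of $H_\QQ$. All these properties spread out over some $\ZZ[1/N_0]$.
\end{proof}

Fix one of these families. By a \emph{base} we mean a regular integral Noetherian scheme $S$, with an snc divisor $D$ and a morphism $\gamma\colon S\to B$ such that $\gamma(S\setminus D)\subset B^\circ$. Here $S$ may have any characteristic. Let $\cX_S$ be the fiber product of schemes. Let $W_S$ be the fiber product of log schemes, which is finite over $\cX_S$.

The scheme $W_S$ is log smooth over $(S,D)$. Hence it is log regular and normal, and $\cX_{S\setminus D}$ is dense in it (\cite[Theorems 8.2 and 4.1]{kato2}). A Noetherian log regular scheme is resolved by a log blow-up (\cite[\S5]{niziol}). So the generic fiber of $\cX_S$ has a regular model $X$ with a projective morphism $\rho\colon X\to\cX_S$. We define the \emph{local canonical ring} and, for affine $S$, the canonical ring by
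$$\cA(S)=\bigoplus_{n\ge0}\rho_*(\omega_{X/S}^{\otimes n}),\qquad \cR(S)=\Gamma(\cX_S,\cA(S)).$$
As in \ref{settings}, $\cA(S)$ does not depend on the resolution, even \'etale locally on $\cX_S$.

We now compute $\cA(S)$ when $S=\Spec O$ is local and $D=\{t_1\cdots t_s=0\}$. Let $\beta\in B$ be the image of the closed point, and let $y_1,\dots,y_r$ be equations of the components of $\Delta$ through $\beta$. Write
\begin{equation}\label{contact}
\gamma^*y_j=\epsilon_j\prod_{l=1}^st_l^{u_{lj}},\qquad\epsilon_j\in O^\times.
\end{equation}
Put $u_l=(u_{lj})_j\in\NN^r$. For $h\in\NN^s$, put $u(h)=\sum h_lu_l$ and $|h|=\sum h_l$.

Let $\xi$ be a geometric point of $\cX$ over $\beta$. By Kato's criterion (\cite[Theorem 3.5]{kato1}), some \'etale neighborhood $U$ of $\xi$ is \'etale over the pull-back of $\Spec\ZZ[P]\to\Aff^r$ by $(y_1,\dots,y_r)$. Here $P$ is a fine saturated monoid containing $\NN^r$, and the torsion of $P^{gp}/\ZZ^r$ has order invertible at $\xi$. After localizing $P$, we have $\Hom(P,\NN)=\sigma_\xi$. Write $\chi^m$ for the monomial of $m\in P^{gp}$, and let $\Theta\subset P^{gp}$ be a set of representatives for $P^{gp}/\ZZ^r$. Let $\Omega$ be an invariant relative logarithmic volume form on the chart. These choices depend on $\xi$ but not on $S$. By properness, the schemes $U\times_BS$ cover $\cX_S$ as $\xi$ varies.

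\begin{lm}\label{formula}
On $U\times_BS$, the sheaf $\cA_n(S)$ is the pull-back of the $O\otimes_{\ZZ[\NN^r]}\ZZ[P]$-module
$$\bigoplus_{m\in\Theta}I_{m,n}(S)\,\chi^m\Omega^n,$$
where $I_{m,n}(S)$ is generated over $O$ by the monomials $t^c$, $c\in\ZZ^s$, which satisfy
\begin{equation}\label{ineq}
\mu_m(u(h))+\langle c,h\rangle+n|h|\ge n\quad\text{for all }h\in\NN^s\setminus\{0\}.
\end{equation}
The algebra $\cA(S)$ is finitely generated over $\oh_{\cX_S}$.
\end{lm}

\begin{proof}
We may compute on the chart. Away from $D$, its ring of functions is free over $O[1/t_1\cdots t_s]$ with basis $\chi^m$, $m\in\Theta$. The lattice points of the cone of $W_S$ are the pairs
$$(w,h)\in\sigma_\xi\times\NN^s\quad\text{with}\quad\pi(w)=u(h).$$
Such a pair is nonzero exactly when $h\ne0$. Let $f\colon X\to S$ be the resolution given by a regular subdivision of this cone, and let $E$ be its reduced boundary. It is the base change of a toric morphism of smooth schemes along $(t,\epsilon)\colon S\to\Aff^s\times\Gm^r$, and this base change is Tor-independent by \eqref{taylor}. So the toric formula $\omega_{X/S}=\oh_X(f^*D-E)\,\Omega$ holds.

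Let $(w,h)$ be the primitive generator of a ray of the subdivision. Along the corresponding divisor, the section $t^c\chi^m\Omega^n$ of $\omega_{X/S}^{\otimes n}$ has order $\ell(w,h)-n$, where
$$\ell(w,h)=m(w)+\langle c,h\rangle+n|h|.$$
On the affine piece of $X$ given by a regular cone, the sections of $\omega_{X/S}^{\otimes n}$ are spanned over $O$ by the monomials with $\ell\ge n$ on the generators of that cone. By \eqref{taylor}, the sections on all of $X$ are spanned by the monomials with $\ell\ge n$ on all ray generators. Every lattice point is a sum of ray generators and $\ell$ is linear. So this is the same as $\ell\ge n$ on all nonzero lattice points. Minimizing over $w$ gives \eqref{ineq}. Since finitely many linear inequalities in $(m,c,n)$ suffice, finite generation follows from Gordan's lemma.
\end{proof}

The same computation applies on a neighborhood of any point of any base. So $\cA(S)$ is finitely generated also when $S$ is not local.

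\section{Base Change}\label{basechange}

Cover $B$ by finitely many affine open sets $B_0$, each with a smooth morphism $(y_1,\dots,y_r)\colon B_0\to\Aff^r_\Lambda$ such that $\Delta=\{y_1\cdots y_r=0\}$ on $B_0$. Fix one of them, and put
$$\sA=\{\alpha\in\NN^r:\alpha_j<(q+1)M\text{ for all }j\}.$$
Take coordinates $\epsilon_j$ on $\Gm^r$, $z_j$ on $\Aff^r$ and $x_\alpha$ on $\Aff^{\sA}$. Our new parameter space is
$$T=\Big\{y_j=\epsilon_j\,z_j^M\prod_{\alpha\in\sA}x_\alpha^{\alpha_j},\ 1\le j\le r\Big\}\subset B_0\times\Gm^r\times\Aff^r\times\Aff^{\sA}.$$
It is affine, and it is smooth over $(\Gm^r\times\Aff^r\times\Aff^{\sA})_\Lambda$. The $z_j$ and $x_\alpha$ define an snc divisor $D_T$. Its complement $T^\circ$ is the product of $B_0\cap B^\circ$ with a torus, so $T$ is integral. Thus $(T,D_T)$ is a base.

Let $S=\Spec O$ be regular local, with snc divisor $t_1\cdots t_s=0$. We call $\phi\colon S\to T$ \emph{admissible} if there are $\alpha(l)\in\sA$ and $k_l\in\NN^r$, for $1\le l\le s$, such that, up to units,
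$$\phi^*x_\alpha=\prod_{\alpha(l)=\alpha}t_l,\qquad\phi^*z_j=\prod_lt_l^{k_{lj}},$$
and $k_{lj}=0$ whenever $\alpha(l)_j<qM$. Then $S$ is a base, with $u_l=\alpha(l)+Mk_l$.

\begin{lm}\label{lift}
Every local base $\gamma\colon S\to B_0$ lifts to an admissible morphism $S\to T$.
\end{lm}

\begin{proof}
Write $\gamma^*y_j$ as in \eqref{contact}. If $u_{lj}<qM$, put $\alpha(l)_j=u_{lj}$ and $k_{lj}=0$. Otherwise write $u_{lj}=\alpha(l)_j+Mk_{lj}$ with $qM\le\alpha(l)_j<(q+1)M$. The formulas above, together with the units $\epsilon_j$ of \eqref{contact}, define $\phi$.
\end{proof}

For $b\in T$, let $\sA_b=\{\alpha:x_\alpha(b)=0\}$, $J_b=\{j:z_j(b)=0\}$ and $a(b)=\#\sA_b$.

\begin{pr}\label{local}
If $\phi\colon S=\Spec O\to T$ is admissible, then pull-back of relative forms from $T^\circ$ to $S\setminus D$ induces an isomorphism
$$\cA(T)\Lt_{\oh_T}O\cong\cA(S).$$
\end{pr}

\begin{proof}
Let $b$ be the image of the closed point, and replace $T$ by $\Spec\oh_{T,b}$. If $y_j(b)\ne0$, then $j\notin J_b$ and $\alpha_j=0$ for all $\alpha\in\sA_b$; we drop such indices $j$. Apply Lemma \ref{formula} to $T$ and to $S$ with the same chart. It suffices to show that $I_{m,n}(T)\Lt O=I_{m,n}(S)$ for fixed $m$ and $n$.

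Write $\mu=\mu_m$ and $\lambda=\lambda_m$. Let $C$ be the set of $c\in\ZZ^{\sA_b}$ such that
\begin{equation}\label{C}
\mu\Big(\sum h_\alpha\alpha\Big)+\langle c,h\rangle+n|h|\ge n\quad\text{for all }h\in\NN^{\sA_b}\setminus\{0\}.
\end{equation}
Applying this to $Mh$ and using Lemma \ref{lattice}(1), we get
\begin{equation}\label{pos}
\lambda\Big(\sum h_\alpha\alpha\Big)+\langle c,h\rangle+n|h|\ge0\quad\text{for all }c\in C,\ h\in\NN^{\sA_b}.
\end{equation}
In particular, $C$ is bounded below. Put $\zeta=\prod_{j\in J_b}z_j^{-\lambda(Me_j)}$.

\medskip\noindent\textbf{Claim 1.} $I_{m,n}(T)$ is generated by the $\zeta x^c$ with $c\in C$.

\smallskip
For a monomial $\zeta x^cz^g$ with $g\in\ZZ^{J_b}$, condition \eqref{ineq} reads
$$\mu\Big(\sum h_\alpha\alpha+Mk\Big)-\lambda(Mk)+\langle c,h\rangle+\langle g,k\rangle+n|h|+n|k|\ge n$$
for all nonzero $(h,k)\in\NN^{\sA_b}\times\NN^{J_b}$. The inequalities with $k=0$ say that $c\in C$. The one with $(h,k)=(0,e_j)$ says that $g_j\ge0$. These imply all the others: for $k\ne0$, the left side is at least $n|k|$, by $\mu\ge\lambda$ and \eqref{pos}. This proves Claim 1.

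\medskip\noindent\textbf{Claim 2.} $I_{m,n}(S)$ is generated by the $\phi^*(\zeta x^c)$ with $c\in C$.

\smallskip
Let $h\in\NN^s$. If $\sum_lh_lk_{lj}>0$, admissibility gives $\sum_lh_l\alpha(l)_j\ge qM$. Repeated use of Lemma \ref{lattice}(2) therefore gives
$$\mu(u(h))=\mu\Big(\sum h_l\alpha(l)\Big)+\sum h_l\lambda(Mk_l).$$
Up to a unit, $\phi^*\zeta=\prod_lt_l^{-\lambda(Mk_l)}$. So $\phi^*\zeta\cdot t^{c'}$ satisfies \eqref{ineq} if and only if
$$\mu\Big(\sum h_l\alpha(l)\Big)+\langle c',h\rangle+n|h|\ge n\quad\text{for all }h\in\NN^s\setminus\{0\}.$$
The first and third terms depend only on the sums $h_\alpha=\sum_{\alpha(l)=\alpha}h_l$, $\alpha\in\sA_b$. When these sums are fixed, the least value of the second term is $\sum c_\alpha h_\alpha$, where $c_\alpha=\min\{c'_l:\alpha(l)=\alpha\}$. So the condition says that this vector $c$ lies in $C$. Equivalently, $t^{c'}$ is a multiple of $\phi^*x^c$ for some $c\in C$. This proves Claim 2.

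\medskip
Thus, up to one common factor, $I_{m,n}(T)$ and $I_{m,n}(S)$ are the extensions of a single monomial ideal of $\ZZ[x_\alpha:\alpha\in\sA_b]$. These $x_\alpha$ form a regular sequence on $T$. They also form a regular sequence on $S$, where they are products of disjoint nonempty sets of the $t_l$. Now apply \eqref{taylor}.
\end{proof}

We pass from $\cA$ to its global sections. Let $T^{adm}$ be the constructible set of points $b\in T$ such that, for each $j\in J_b$, some $\alpha\in\sA_b$ has $\alpha_j\ge qM$. If $\phi$ is admissible, then every point $\mathfrak p\in S$ satisfies
\begin{equation}\label{height}
\phi(\mathfrak p)\in T^{adm},\qquad a(\phi(\mathfrak p))\le\#\{l:t_l\in\mathfrak p\}\le\hgt\mathfrak p.
\end{equation}

\begin{pr}\label{slice}
Let $b$ be a closed point of $T_\CC$ lying over $T^{adm}$. There is a smooth germ $S=\Spec O\subset T_\CC$ at $b$, of dimension $a(b)$, such that $S\to T$ is admissible and $\cR(T)\Lt_{\oh_T}O\cong\cR(S)$.
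\end{pr}

\begin{proof}
The $x_\alpha$ with $\alpha\in\sA_b$ and the $z_j$ with $j\in J_b$ are part of a system of local coordinates at $b$. For each $j\in J_b$, choose $\alpha^j\in\sA_b$ whose $j$-th entry is at least $qM$. Let $\theta_1,\dots,\theta_e$ be the functions $z_j-x_{\alpha^j}$ together with the remaining local coordinates. Let $S$ be their common zero scheme. The $x_\alpha$ with $\alpha\in\sA_b$ are coordinates on $S$. Taking them as the $t_l$, we see that $S\to T$ is admissible.

We work over a small affine neighborhood of $b$. Put $Y=\Proj\cA(T_\CC)$. This is the relative canonical model of a resolution of $W_{T_\CC}$. So $Y$ has canonical singularities and is Cohen--Macaulay. After trivializing $K_{T_\CC}$, we have $\cR_n(T_\CC)=H^0(Y,nK_Y)$. Let
$$Y_i=\{\theta_{i+1}=\dots=\theta_e=0\}\subset Y.$$
By Proposition \ref{local}, we have $Y_0=\Proj\cA(S)$ as schemes over the germ $S$. Hence $Y_0$ is a variety with canonical singularities, of codimension $e$ in $Y$, and its pluricanonical forms compute $\cR(S)$. In particular, the $\theta_i$ form a regular sequence on $Y$ along $Y_0$.

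Apply Lemma \ref{ext} successively to $Y_0\subset Y_1,\dots,Y_{e-1}\subset Y_e=Y$. For $n\ge1$, the resulting exact sequences show that the Koszul complex of $\theta_1,\dots,\theta_e$ on $\cR_n(T_\CC)_b$ is a resolution of $\cR_n(S)$. The map to $\cR_n(S)$ is restriction of relative forms, as one sees over $T^\circ$, where the family is smooth. In degree zero we have $\cR_0(T)=\oh_T$ and $\cR_0(S)=O$.
\end{proof}

By Lemma \ref{fg}, we can choose a finitely generated graded $\oh_T$-subalgebra $\cU\subset\cR(T)$ with $\cU\otimes\QQ=\cR(T)\otimes\QQ$.

\begin{tm}\label{global}
There is an integer $N_T$ with the following property. Let $\phi\colon S=\Spec O\to T$ be admissible. Suppose that the residue characteristic of $O$ is zero or greater than $N_T$, and that its fraction field $K$ has characteristic zero. Then $\cU\otimes_{\oh_T}O\to\cR(S)$ is an isomorphism.
\end{tm}

\begin{proof}
Take a finite affine open cover $\{U_i\}$ of $\cX_T$, and put
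$$\cE=\prod_i\Gamma(U_i,\cA(T)),\qquad Q=\cE/\cU.$$
The algebra $\cE$ is finitely generated over $\oh_T$. For admissible $S\to T$, let $\cE_S$ be the corresponding algebra for $\cA(S)$ and the pulled back cover. Proposition \ref{local} gives $\cE\Lt O=\cE_S$. The quotient $\cE_S/\cR(S)$ is torsion free over $O$, because it embeds in the product of the modules of sections of $\cA(S)$ on the overlaps. Consider the following condition on a point $b\in T^{adm}$:
\begin{equation}\label{vanish}
\Tor_i^{\oh_T}(Q,k(b))=0\quad\text{for all }i\ge\max(1,a(b)).
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{Condition \eqref{vanish} holds if $k(b)$ has characteristic zero.}

Embedding $k(b)$ in $\CC$, we may take $b$ to be a closed point of $T_\CC$. Let $S=\Spec O$ be the germ of Proposition \ref{slice}. Then $Q\Lt O$ is the torsion free module $\cE_S/\cR(S)$, placed in degree zero. Hence
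$$\Tor_i^{\oh_T}(Q,\CC)=\Tor_i^O(\cE_S/\cR(S),\CC).$$
This vanishes for $i>\dim O=a(b)$. For $i=a(b)\ge1$ it is the socle of a torsion free module, so it vanishes too.

\smallskip\noindent\textbf{Step 2.} \emph{Condition \eqref{vanish} holds if $k(b)$ has large characteristic.}

By Lemma \ref{constr}, the points of $T^{adm}$ where \eqref{vanish} fails form a constructible set. By Step 1 and Chevalley's theorem, its image in $\Spec\ZZ$ is a finite set of primes. Let $N_T$ be a bound for them.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Let $S$ be as in the theorem. By \eqref{height} and \eqref{vanish}, the complex $Q\Lt O$ satisfies the hypothesis of Lemma \ref{tor}. So $\Tor_1(Q,O)=0$, and $Q\otimes O$ is torsion free. We obtain inclusions
$$\cU\otimes O\subset\cR(S)\subset\cE_S,$$
in which $\cR(S)/(\cU\otimes O)\subset Q\otimes O$ is torsion free.

It remains to compare ranks. Let $P_n$ be the $n$-th plurigenus of the generic fiber of $\cX\to B$. The finite module $\cU_n$ has generic rank $P_n$, so $\dim_K(\cU_n\otimes K)\ge P_n$. Plurigenera are constant in smooth projective families in characteristic zero (\cite{siu}), so $\dim_K(\cR_n(S)\otimes K)=P_n$. Hence $\cR(S)/(\cU\otimes O)$ is also a torsion module, and it is zero.
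\end{proof}

\section{Canonical Rings and Base Point Freeness}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(T_i,\cU_i)$ be the finitely many pairs that Section \ref{basechange} attaches to the families of Proposition \ref{families} and their open sets $B_0$. Choose $N$ larger than $N_0$, than all the $N_{T_i}$, and than the degrees in a finite homogeneous presentation of each $\cU_i$.

Let $S$ and $V$ be given. Then $S$ is a $\Lambda$-scheme. By \ref{obs} and Proposition \ref{families}(4), $V$ is birational to the fiber of some $\cX\to B$ over a $K$-point of $B^\circ$. This point is a rational map $\gamma\colon S\dashrightarrow B$. Fix a projective embedding of $B$. Let $\cI$ be the product of the base ideal of $\gamma$ with the ideal of a proper closed subset outside of which $\gamma$ is a morphism to $B^\circ$.

Suppose that $\cI\oh_{S'}$ is invertible with snc support $D$. Then both of its factors are invertible. So $\gamma$ extends to a morphism $S'\to B$ which sends $S'\setminus D$ into $B^\circ$. Thus $(S',D)$ is a base, and resolving $W_{S'}$ gives (1). The spectrum of any local ring of $S'$ maps into some $B_0$. By Lemma \ref{lift}, this map lifts to an admissible morphism to some $T_i$. Theorem \ref{global} now gives (2), and (3) follows.
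\end{proof}

In the corollaries, $V$ and $S'$ are as in Theorem \ref{main}, and $S'$ is excellent. Recall that $S'=S$ is allowed when $\dim S=1$. A model $X$ has \emph{canonical singularities} if $K_{X/S'}$ is $\QQ$-Cartier and all prime divisors on normal birational models have nonnegative discrepancy. In that case $\cR_n(V/S')=f_*\oh_X(nK_{X/S'})$.

\begin{co}\label{free}
Let $f\colon X\to S'$ be a model with canonical singularities on which $K_{X/S'}$ is relatively semi-ample. Then the Cartier index of $K_{X/S'}$ is at most $N$ at every point, and $N!\,K_{X/S'}$ is relatively base point free.
\end{co}

\begin{proof}
We may assume that $S'$ is affine. Let $\xi\in X$. Some Cartier multiple of $K_{X/S'}$ has a section which does not vanish at $\xi$. Write it as a polynomial in generators of degree $\le N$. One of its monomials does not vanish at $\xi$. The divisor of this monomial is the sum of the effective Weil divisors of its factors. So some generator, of degree $n\le N$, has a divisor which misses $\xi$. Then $nK_{X/S'}$ is Cartier at $\xi$, and the $(N!/n)$-th power of that generator does not vanish there.
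\end{proof}

Over $\CC$, with $V$ of general type, the base point free theorem shows that Corollary \ref{free} applies to every relatively minimal model.

\begin{co}\label{can}
Let $V$ be of general type with volume $\le v$, and let $N=N(d,v)$ be as in \ref{obs}. Then $Z=\Proj\cR(V/S')$ is a model of $V$ with canonical singularities, and $N!\,K_{Z/S'}$ is Cartier and relatively ample. All geometric fibers of $Z\to S'$, with their scheme structure, are geometric fibers of a single projective morphism of schemes of finite type over $\ZZ$, which depends only on $d$ and $v$.
\end{co}

\begin{proof}
For the last assertion take $\coprod\Proj\cU_i\to\coprod T_i$. For the first we recall Reid's argument (\cite{reid1}), which works in any characteristic. Assume that $S'$ is affine, and write $K$ for relative canonical divisors. Let $X$ be a regular model. Choose $e$ such that $\bigoplus_k\cR_{ke}$ is generated by $\cR_e$. Let $\nu\colon X'\to X$ be the normalized blow-up of the base ideal of $|eK_X|$.

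The scheme $Z$ is normal, and the morphism $g\colon X'\to Z$ is birational since $V$ is of general type. With $H=\oh_Z(e)$ we have
$$eK_{X'}\ge e\nu^*K_X\ge g^*H.$$
Put $F=eK_{X'}-g^*H$. Then $H^0(X',k(g^*H+F))=\cR_{ke}=H^0(Z,kH)$ for all large $k$. Since $H$ is ample, this forces $g_*\oh_{X'}(F)=\oh_Z$, so $F$ is $g$-exceptional. Therefore $eK_Z=H$ and $\nu^*K_X\ge g^*K_Z$. As $X$ is regular, $Z$ has canonical singularities. Corollary \ref{free} bounds the index.
\end{proof}

In particular, the number of components of a fiber of $Z$, their multiplicities, and the embedding dimension of the fiber are bounded in terms of $d$ and $v$. Also, a $d$-fold of general type and volume $\le v$ over any number field $K$ has a canonical model over $\oh_K[1/N!]$. The primes removed depend neither on $K$ nor on the variety.

\section{Remarks}\label{remarks}

\subsection{}
The bounds of Konno and Lee do not depend on the genus. This is special to curves. Let $Y$ be the weighted blow-up of a point of $\PP^3_\CC$ with weights $(1,1,e)$, where $e\ge2$. It has one singular point, which is terminal of index $e$. Take a very ample $H$ with $K_Y+H$ ample, and let $X\subset Y\times\PP^1$ be the total space of a general pencil in $|H|$. Then $X\to\PP^1$ is a canonical model with a point of index $e$, and its general fiber is a surface of general type. By the proof of Corollary \ref{free}, its relative canonical ring needs a generator of degree divisible by $e$. So $N(2,v)$ is unbounded in $v$. Products with curves of genus two give the same for all $d\ge2$.

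\subsection{}
The blow-up of the base cannot be omitted, even for curves of genus three. Let $Y\to S=\Aff^3_\CC$ be the weighted blow-up with weights $(1,1,e)$, and take $H$ as above. Let $X\subset Y\times\PP^2$ be a general divisor of type $H\boxtimes\oh(4)$. Then $X$ has canonical singularities, $K_X$ is ample over $S$, and the generic fiber is a smooth plane quartic. The morphism $X\to Y$ is smooth over the singular point, so $X$ has points of index $e$. Hence the relative canonical ring over $S$ of a resolution of $X$ needs a generator of degree divisible by $e$.

\subsection{}
Outside general type, the degree in \ref{settings}(3) must be measured over $K$, not over $\bar K$. Near a fiber of type ${}_eI_0$ of a minimal elliptic surface, lying over a point $s$, the relative canonical ring is $\bigoplus_n\oh_S(\lfloor n(e-1)/e\rfloor s)$. It needs a generator of degree $e$, although the geometric generic fiber is a plane cubic.

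\subsection{}
For an infinite field $K$, the proof of Theorem \ref{main} uses $\operatorname{char}K=0$ only to compare plurigenera at the end of Theorem \ref{global}. Suppose that every smooth complex projective $d$-fold is uniruled or has a good minimal model. Then Theorem \ref{main} also holds for infinite $K$ of characteristic $p>N$, after enlarging $N$.

Indeed, let $\Sigma\subset B^\circ$ be integral and closed, with generic point of characteristic zero. By Noetherian induction, it suffices to show that all plurigenera are constant on one dense open subset of $\Sigma$. We may pass to a generically finite cover of $\Sigma$. If the generic fiber is uniruled, we spread out a free rational curve, and all plurigenera vanish nearby. Otherwise we spread out a good minimal model $V'$ and a common resolution, with $eK_{V'}$ Cartier and base point free. The finitely many modules $\bigoplus_kH^j(V',(ke+i)K_{V'})$, $0\le i<e$, are finite over a polynomial ring. Generic freeness and cohomology and base change then give the constancy.

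The assumption is known for $d\le3$. It has been announced for all $d$ in \cite{oa1} and \cite{oa2}. Nothing else in this paper depends on it.

\subsection{}
The proof gives no explicit value of $N$. It also says nothing about the finitely many excluded primes, which Lee's theorem does cover for curves. It would be interesting to know whether they can be included for $d\ge2$.

\end{document}
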